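\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\qq}{\mathfrak{q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\suc}{succ}
\DeclareMathOperator{\Aut}{Aut}

\title[A root-free bijection and Brownian surfaces]{A root-free bijection for maps, and Brownian surfaces of every topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a version of the Chapuy--Dołęga bijection between bipartite quadrangulations and labeled one-face maps that uses no root: the level loops are oriented freely on both sides. By orienting them at random, we prove that uniform bipartite quadrangulations with $n$ faces on any fixed compact surface, orientable or not, converge in the Gromov--Hausdorff--Prokhorov sense when distances are divided by $n^{1/4}$. Boundary components of length of order $\sqrt n$ are allowed. The limit is almost surely homeomorphic to the surface and has Hausdorff dimension $4$. Such a convergence was known only for orientable surfaces. We also answer, negatively, a question of Chapuy and Dołęga on unrooted maps.
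\end{abstract}

\maketitle

\section{Introduction}

\subsection{Maps}
A \emph{map} is a graph drawn on a surface so that all its faces are discs. With its graph distance, a large random map is a discrete model of a random metric on the surface, and a basic question is whether this model has a limit. The usual way to study its distances is through bijections with labeled one-face maps. This paper gives a bijection that is flexible enough to settle the question for quadrangulations of all compact surfaces.

\subsection{Orientable surfaces}
Let $\qq_n$ be a uniform rooted bipartite quadrangulation with $n$ faces on a surface $\Sf$, and let $\gamma_n=(8n/9)^{1/4}$. On the sphere, Chassaing and Schaeffer \cite{CS} showed that distances are of order $\gamma_n$. Le Gall \cite{LG13} and Miermont \cite{Mie13} then proved that
\begin{equation}\label{eq:main}
\big(V(\qq_n),\ \gamma_n^{-1}d_{\qq_n},\ \text{uniform measure}\big)\xrightarrow[n\to\infty]{(d)}\mathcal X_\Sf ,
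\end{equation}
where $\mathcal X_\Sf$ is the Brownian sphere. In higher genus, Bettinelli \cite{Bet10,Bet12} used the Marcus--Schaeffer bijection \cite{CMS} to obtain subsequential limits, and found their dimension and topology. Bettinelli and Miermont \cite{BM1,BM2} established \eqref{eq:main} for all orientable surfaces, with or without boundary.

\subsection{Non-orientable surfaces and main results}
Chapuy and Dołęga \cite{CD} extended the Marcus--Schaeffer bijection to all closed surfaces, and deduced the convergence of the radius and of the profile of distances. They announced \eqref{eq:main} as future work with Bettinelli. To our knowledge no proof has appeared, for any non-orientable surface. Their bijection chooses local orientations by exploring the whole map from its root. A planar part of the one-face map is therefore not decoded in the way it would be inside a tree, which obstructs a comparison with the sphere.

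We remove the exploration. The local choices amount to orienting the \emph{level loops} of Bettinelli \cite{Bet22}. If this orientation is kept as part of the data, one obtains a bijection that needs no root and preserves the loops (Theorem~\ref{thm:bij}). One may thus orient each loop by an independent fair coin, and a uniform quadrangulation still corresponds to a uniform one-face map. The decoding is now locally the same, in law, on every surface.

Our main result follows from this: \emph{the convergence \eqref{eq:main} holds on every compact surface, in the Gromov--Hausdorff--Prokhorov sense, and the limit is almost surely homeomorphic to the surface and of Hausdorff dimension $4$}. Closed surfaces are treated in Theorem~\ref{thm:closed} and surfaces with a boundary in Theorem~\ref{thm:boundary}. The proof relies on the known cases of the sphere and the disc, but not on \cite{BM2}.

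Chapuy and Dołęga also asked whether their root can be replaced by an orientation of the neighbourhood of the pointed vertex \cite[\S3.1]{CD}. We show that it cannot (Proposition~\ref{prop:unrooted}).

\subsection{Related work}
The closest construction is \cite{Bet22}, which orients the level loops from the root and covers arbitrary face degrees. Our local rules are those of \cite{CMS,CD,Bet22}; what is new is to leave the orientation free. The absence of non-orientable Brownian surfaces is pointed out in \cite[\S4]{Cha}. We borrow the scheme decomposition from \cite{CMS}, the re-rooting argument from \cite{LG13}, the idea of cutting along finitely many geodesics from \cite{LG13,BM1,BM2}, and the use of laminations from \cite{LGP}.

\subsection{Open questions}
We only treat quadrangulations, and we expect the same limits for other families of maps. In the orientable case, \cite{BM2} also covers boundary measures and boundaries of length $o(\sqrt n)$. We do not consider these refinements.

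\subsection{Structure of the paper}
Section~\ref{sec:def} contains the definitions and the results we quote. Section~\ref{sec:bij} gives the bijection. Section~\ref{sec:prob} proves \eqref{eq:main} for closed surfaces, and Section~\ref{sec:holes} extends the bijection and the convergence to surfaces with a boundary.

\section{Surfaces, maps, and the Brownian sphere}\label{sec:def}

\subsection{Labeled maps}
We follow the terminology of \cite{CD}. The surface $\Sf$ is compact, connected and without boundary, of Euler characteristic $2-2h$. Maps are considered up to homeomorphism, and a root is an oriented corner. A map with one face is \emph{unicellular}.

A map is \emph{labeled} if its vertices carry integers $\ell(v)$, defined up to a common additive constant, that differ by at most $1$ along each edge. A quadrangulation is \emph{graded} if it is labeled and these differences are exactly $1$. Each edge at a vertex is then an \emph{up-edge} or a \emph{down-edge}, and a vertex with no down-edge is a \emph{source}. Graded quadrangulations with a single source are the same thing as pointed bipartite quadrangulations, labeled by the distance to the pointed vertex.

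\subsection{Gluing a circle}
For a continuous function $Z$ on a circle, let
\[
d_Z(s,t)=\min_J\big(Z(s)+Z(t)-2\min\nolimits_JZ\big),
\]
where $J$ ranges over the two intervals joining $s$ and $t$. This is a pseudo-metric. Let $\sim$ be an equivalence relation such that $Z$ is constant on its classes. A \emph{chain} is a finite sequence of steps, each of which either joins two equivalent points, at no cost, or joins $s$ to $t$ at cost $d_Z(s,t)$. The infimum of the costs of chains between two points is the \emph{glued pseudo-metric} $D^*$. It is the largest pseudo-metric below $d_Z$ that vanishes on $\sim$. It is continuous, and $D^*(s,t)\ge|Z(s)-Z(t)|$.

\subsection{The Brownian sphere}
Let $C$ be a Brownian excursion of duration $A$, seen on a circle. Given $C$, let $Z$ be the continuous centered Gaussian process with $Z(0)=0$ and $\mathbb E(Z(s)-Z(t))^2=d_C(s,t)$. Take $\sim$ to be $\{d_C=0\}$; its classes are finite. The Brownian sphere of area $A$ is the quotient of the circle by $\{D^*=0\}$.

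We always divide contour times by $2n$, heights in trees by $\sqrt{2n}$, and labels and distances in quadrangulations by $\gamma_n$. We use the following results.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $m/n\to A$, the contour and label functions of a uniform rooted labeled plane tree with $m$ edges converge in law to $(C,Z)$. This law is invariant under re-rooting \cite{CS,MM}.
\item\label{S2} If $U,V$ are independent uniform times, then $D^*(U,V)$ has the same law as $Z(U)-\min Z$ \cite[Cor.~7.3]{LG13}.
\item\label{S3} Almost surely, $D^*(s,t)=0$ if and only if $s\sim t$ or $d_Z(s,t)=0$ \cite[Thm.~3.4]{LG07}. No time is a one-sided local minimum of both $C$ and $Z$ (\cite[Lemma~3.2]{LGP}, see also \cite{Bet15}).
\item\label{S4} Almost surely, for every $\eta>0$, the function $Z$ is Hölder of exponent $\frac14-\eta$, and balls of radius $r$ have volume $O(r^{4-\eta})$, uniformly in their center \cite{LG07,LG10}.
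\end{enumerate}

\section{The bijection}\label{sec:bij}

\subsection{Statement of the result}
In a labeled map, an \emph{arc of level $i$} is a portion of the contour of a face, made of at least two edge-sides, whose extreme corners have label $i$ and whose inner corners have larger labels. Each side of an edge labeled $(i,i+1)$ is the extreme edge-side of exactly one arc. Linking the two sides of every such edge arranges the arcs into cycles, the \emph{level loops}. An \emph{orientation} gives a direction to each arc so that every such edge has one initial and one terminal side.

In a graded quadrangulation, a corner is a \emph{valley}, a \emph{peak} or a \emph{slope} according to whether it lies between two up-edges, two down-edges, or one of each. A face labeled $(i-1,i,i-1,i)$ has no slope. A face labeled $(i-1,i,i+1,i)$ has two, which form a \emph{pair}. Around a vertex that is not a source, a maximal sequence of consecutive up-edges is a \emph{fan}. Each fan is delimited by two slopes and each slope delimits one fan. Hence fans and pairs form cycles, the \emph{level loops} of the quadrangulation. An \emph{orientation} selects one slope of each pair so that every fan has exactly one selected slope.

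On both sides, an object with $N$ level loops has $2^N$ orientations.

\begin{theorem}\label{thm:bij}
For every $\Sf$ and $n\ge1$, there is a bijection $\Lambda$ from labeled maps on $\Sf$ with $n$ edges and an orientation, to graded quadrangulations on $\Sf$ with $n$ faces and an orientation. It uses no root and commutes with homeomorphisms. The faces of the map correspond to the sources, its vertices to the other vertices (with the same labels), its corners to the edges, and its level loops to the level loops.
\end{theorem}

The bijection of \cite{CD} corresponds to one root-dependent choice of orientation. With several sources, one gets a version of Miermont's bijection \cite{Mie09}, also extended in \cite{CD}.

\subsection{From labeled maps to quadrangulations}\label{sec:Lambda}
Let $\mm$ be a labeled map with an orientation $o$, and color its edges red. In each face $f$, add a vertex $w_f$ whose label is one less than the minimum label of $f$, and join it to all corners of minimum label. Any other corner $c$, of label $i+1$, is an inner corner of exactly one arc of level $i$. Join $c$ to the terminal corner of that arc. The new edge is the \emph{chord} of $c$, and its other end is $\suc(c)$. Since arcs are nested or have disjoint interiors, the chords can be drawn without crossings.

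The chords cut each face into \emph{areas} with one red side each. Indeed, consider an arc of level $i$ directed from $a$ to $b$, with corners $c_1,\dots,c_r$ of label $i+1$, and note that $\suc(a)=\suc(b)$.
\begin{itemize}
\item The terminal side $c_rb$ lies in a digon.
\item The initial side $ac_1$ lies in the quadrilateral $(a,c_1,b,\suc(b))$.
\item Between $c_j$ and $c_{j+1}$ there is either an arc of level $i+1$, to which the same description applies, or a single edge-side, which lies in a triangle with third vertex $b$.
\end{itemize}
The last alternative also holds between consecutive corners of minimum label, with $w_f$ in place of $b$.

Erasing a red edge merges two triangles, or a digon and a quadrilateral. The chords therefore form a graded quadrangulation with $n$ faces, whose sources are the $w_f$.

The chords $c_1b,\dots,c_rb$ form a fan, and all fans arise in this way. One slope of this fan is the corner $b$ of the quadrilateral. The other is the corner that contained the red edge $c_rb$, and we select it. These two slopes lie in the faces that contained the two extreme edges of the arc. So the level loops of the two objects correspond, and our selection is an orientation. This defines $\Lambda(\mm,o)$.

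\subsection{From quadrangulations to labeled maps}\label{sec:Phi}
Let $\qq$ be a graded quadrangulation with an orientation. In each face draw a red edge, joining the two peaks if there are two, and the peak to the selected slope otherwise. This cuts the faces into triangles, digons and quadrilaterals as above.

\begin{proof}[Proof of Theorem~\ref{thm:bij}]
This rule recovers $\mm$ from $\Lambda(\mm,o)$, and also $o$, since the terminal sides are those lying in digons. It remains to show that every oriented $\qq$ is obtained from its red edges by $\Lambda$.

Around a vertex that is not a source, two consecutive down-edges are separated either by a peak, or by a fan and its two slopes. In both cases exactly one red half-edge lies between them. Cut $\Sf$ along the red edges. Each such vertex splits into sectors with exactly one down-edge each. In the cut surface, the edges of $\qq$ therefore form a forest with one tree per source. Every area has exactly one red side, so the cut surface retracts onto this forest, and its components are discs. Thus the red edges form a labeled map $\mm$ with one source in each face, and the sectors are its corners.

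Consider a fan at a sector $b$ of label $i$. Let $c_1,\dots,c_r$ be the upper ends of its edges, listed from the unselected slope to the selected one. The unselected slope lies in a quadrilateral with red side $ac_1$, where $\ell(a)=i$, and the selected one gives a red side $c_rb$. We claim that these are the extreme sides of an arc from $a$ to $b$ whose corners of label $i+1$ are $c_1,\dots,c_r$.

We use descending induction on $i$. The area between $bc_j$ and $bc_{j+1}$ is either a triangle, with red side $c_jc_{j+1}$, or a quadrilateral. In the second case, $c_j$ or $c_{j+1}$ is the unselected slope of a fan of level $i+1$, so by induction they are the two ends of an arc of level $i+1$. Concatenating proves the claim.

Every arc is obtained in this way, since each of its corners of label $i+1$ has a down-edge. Direct it from $a$ to $b$. Each red edge labeled $(i,i+1)$ lies between a digon and a quadrilateral, so this is an orientation $o$ of $\mm$. By the claim, $\Lambda(\mm,o)$ is $\qq$ with its given orientation.
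\end{proof}

\begin{corollary}\label{cor:unif}
There are twice as many rooted pointed bipartite quadrangulations with $n$ faces on $\Sf$ as rooted labeled unicellular maps with $n$ edges. If the latter is uniform and is given a uniform orientation, its image under $\Lambda$ (with a uniform root) is a uniform rooted pointed quadrangulation.
\end{corollary}

\begin{proof}
A root of the quadrangulation consists of a chord, one of its sides and one of its ends. This amounts to a root of the unicellular map and a sign. Give each oriented object the weight $2^{-N}$. This weight is preserved by $\Lambda$, and on each side it sums to $1$ over the orientations.
\end{proof}

The distance bound of \cite{CD} holds for all orientations.

\begin{lemma}\label{lem:bound}
If $J$ is an interval of the contour of a face, joining the corners $c$ and $c'$, then their distance in $\Lambda(\mm,o)$ is at most $\ell(c)+\ell(c')-2\min_J\ell+2$.
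\end{lemma}

\begin{proof}
By induction, $\suc^j(c)$ is the terminal corner of the arc of level $\ell(c)-j$ that contains $c$, or is $w_f$. The same holds for $c'$, and the two sequences meet at level $\min_J\ell-1$.
\end{proof}

\subsection{Digression: unrooted maps}
The orientation in Theorem~\ref{thm:bij} cannot be traded for a single local orientation.

\begin{proposition}\label{prop:unrooted}
On the projective plane, for $n=3$, there are strictly more unrooted pointed bipartite quadrangulations with an oriented neighbourhood of the pointed vertex than unrooted labeled unicellular maps with an oriented face.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:unif}, the sum of $1/|\Aut|$ is the same over both families. It suffices to compare the sums of $1-1/|\Aut|$.

A unicellular map is a one-sided cycle with trees attached, and its automorphisms rotate the face. One map has $|\Aut|=6$: the $3$-cycle with constant labels. Five have $|\Aut|=2$: the $3$-cycle with either of its two nonconstant labelings, and the loop with a pendant edge on each side, with three symmetric labelings. There is no other symmetric map, so the sum is $\frac56+\frac52$.

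By Tutte's bijection, the first family consists of the maps with three edges and an oriented pointed vertex $v$. Three one-sided loops crossing at $v$ give $|\Aut|=6$. Nine further objects are invariant under a half-turn at $v$. They consist of a one-sided cycle through $v$, which is:
\begin{itemize}
\item of length $3$ (one object);
\item of length $1$, with a pendant edge on each side, or a contractible loop on each side (two objects);
\item of length $2$, crossed by a one-sided loop at one of its vertices (two objects);
\item of length $2$, with a pendant edge or a contractible loop at the other vertex (four objects, since these two maps have no reflection at $v$).
\end{itemize}
The sum is therefore at least $\frac56+\frac92$.
\end{proof}

\section{The scaling limit}\label{sec:prob}

\begin{theorem}\label{thm:closed}
Let $\qq_n$ be a uniform rooted bipartite quadrangulation with $n$ faces on a closed surface $\Sf$, orientable or not. Then \eqref{eq:main} holds for the Gromov--Hausdorff--Prokhorov topology, where $\mathcal X_\Sf$ is the space defined in Section~\ref{sec:scheme}. Almost surely, $\mathcal X_\Sf$ is homeomorphic to $\Sf$ and has Hausdorff dimension $4$.
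\end{theorem}

The case of the sphere is known, so we assume $h>0$. The number of vertices of $\qq_n$ is deterministic, so pointing it introduces no bias. By Corollary~\ref{cor:unif} we may take $\qq_n=\Lambda(\uu_n,o)$, with $\uu_n$ a uniform labeled unicellular map and $o$ a uniform orientation. The letter $K$ denotes constants that do not depend on $n$.

\subsection{Schemes and the limiting space}\label{sec:scheme}
A \emph{bimarked tree} is a labeled plane tree with two distinct marked vertices $a,b$. The path between them is its \emph{spine}. Its parameters are its number $m$ of edges, the length $\sigma$ of the spine, and $\Delta=\ell(b)-\ell(a)$. It is a path with a tree in each of its $2\sigma$ corners. Hence the number of bimarked trees with given parameters is $12^mv(m,\sigma,\Delta)$, where
\[
v(m,\sigma,\Delta)=\frac{\sigma}{m}\,4^{-m}\binom{2m}{m-\sigma}\,p_\sigma(\Delta)
\]
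and $p_\sigma$ is the law of a sum of $\sigma$ independent uniform elements of $\{-1,0,1\}$. Let $\mu_m$ be the uniform law on the $\frac12 3^m\binom{2m}m$ bimarked trees with $m$ edges.

Mark a uniform vertex $x_0$ of $\uu_n$ and repeatedly delete the leaves other than $x_0$. What remains is the \emph{core}. Its \emph{nodes} are $x_0$ and the vertices of degree at least $3$, and its \emph{branches} are the paths between nodes. Replacing each branch by an edge gives the \emph{scheme}. We forget the root of $\uu_n$ and root the scheme uniformly. By Euler's formula there are finitely many schemes, and we call \emph{dominant} those with the most edges.

For each scheme, fix a direction on each edge and a local orientation at each vertex. Give the tree in each corner of a node to the branch that follows this corner. Each branch $e$ then becomes a bimarked tree $T_e$. Cut $T_e$ at the middle vertex of its spine, giving one of the two trees there to each half. The resulting bimarked trees are the \emph{pieces}. The contour of a piece splits, at a corner of $a$ and a corner of $b$, into two \emph{flanks}. The contour of $\uu_n$ is the concatenation of all the flanks, in an order and with directions dictated by the scheme.

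\begin{lemma}\label{lem:scheme}
\begin{enumerate}[label=(\roman*)]
\item The scheme is dominant with probability tending to $1$. It converges in law jointly with the rescaled contour functions, label functions and flank lengths of the pieces.
\item For every $\eps>0$ there are $K,\eta>0$ and events $G_n$ of probability at least $1-\eps$ for large $n$, on which each piece has at least $\eta n$ edges, such that for every bimarked tree $T$ with $m$ edges,
\[
\mathbb P(G_n,\ \text{a given piece equals }T)\le Kn^{-1}\mu_m(T).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a scheme with $E$ edges and $V=E+1-2h$ vertices. Its probability, jointly with the parameters of the $T_e$, is proportional to $E^{-1}\prod_ev(m_e,\sigma_e,\Delta_e)$. Here $\sum m_e=n$, and the $\Delta_e$ are the increments of a labeling of the nodes. The usual Gaussian estimates give
\[
v(m,\sigma,\Delta)\le K\sigma^{1/2}m^{-3/2}\exp\big(-(\sigma^2/m+\Delta^2/\sigma)/K\big),
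\]
and therefore
\begin{equation}\label{eq:sums}
\sum_{\sigma,\Delta}v(m,\sigma,\Delta)\le Km^{-1/2},\qquad
\sup_\Delta\sum_\sigma v(m,\sigma,\Delta)\le Km^{-3/4}.
\end{equation}
Apply the first bound to the edges of a spanning tree, whose increments determine the labels of the nodes, and the second to the $2h$ other edges. Both powers of $m$ are integrable at $0$. Summing over the $m_e$, the total weight of the scheme is $O(n^{(E-h)/2-1})$.

The same bounds show that only an arbitrarily small part of this order comes from parameters $(m_e/n,\sigma_e/n^{1/2},\Delta_e/n^{1/4})$ outside a large compact subset of $(0,\infty)^2\times\mathbb R$. On such a compact set, the local limit theorem shows that $n^{5/4}v$ converges uniformly to a positive continuous function. By Riemann summation, the total weight is asymptotic to a positive multiple of $n^{(E-h)/2-1}$, and the rescaled parameters converge in law.

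Given the parameters, the $T_e$ are independent. Each consists of a uniform forest of $2\sigma_e$ trees with free label increments, and an independent bridge giving the labels of the spine. After rescaling, the contour of the forest converges to a Brownian first-passage bridge, its labels to the head of the Brownian snake driven by it, and the bridge to a Brownian bridge \cite[\S5]{Bet10}. The ends of the flanks are first-passage times of this contour at prescribed levels, so they converge too. This proves (i).

For (ii), let $G_n$ be the event that the scheme is dominant and that the rescaled parameters of all pieces lie in a large compact set. Fix one piece to be $T$. The other half of its branch has at most two possible spine lengths, so it has weight at most $Kn^{-5/4}$. Each of the $E-1$ other branches has weight at most $Kn^{-3/4}$. There are at most $n^{E-1}$ choices for the sizes and $Kn^{(V-1)/4}$ for the labels of the nodes. Dividing by $n^{(E-h)/2-1}$ bounds the probability by $K12^{-m}n^{-1/2}$, whereas $\mu_m(T)$ is of order $12^{-m}m^{1/2}$.
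\end{proof}

In the limit, each piece $T$ becomes a circle with a contour function, a label function and two marked times. We write $D^*_T$ for its glued pseudo-metric. Concatenating the flanks gives a circle $\TT$ of length $1$ with a continuous label function $Z$. Let $\sim$ be the relation on $\TT$ generated by the relations $\{d_C=0\}$ of the pieces, and let $D^*$ be the glued pseudo-metric. We define
\[
\mathcal X_\Sf=\TT/\{D^*=0\},
\]
with the metric $D^*$ and the image of Lebesgue measure.

\subsection{The upper bound, and the planar case}\label{sec:upper}
Let $D_n$ be the rescaled distance in $\qq_n$ between corners of $\uu_n$, interpolated to a function on $\TT^2$. By Lemma~\ref{lem:bound} and the triangle inequality, $(D_n)$ is tight, and any joint subsequential limit $D$ is a continuous pseudo-metric with $D\le d_Z$.

Let $s<t$ be consecutive equivalent times of a piece. Then $C>C(s)$ on $(s,t)$, so $s$ and $t$ are limits of the two ends of discrete excursions, which are corners of one vertex. Hence $D$ vanishes on $\sim$, and
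\begin{equation}\label{eq:upper}
D\le D^*.
\end{equation}

As in \cite{CD}, direct the edges of a spanning tree of $\uu_n$ away from some vertex. Let $x(s)$ be the head of the edge visited at time $s$, or any of its ends if it is not in the tree. If $U$ is a uniform time, the law of $x(U)$ is within $o(1)$ of the uniform law on $V(\qq_n)$ in total variation. Consequently the uniform convergence of $D_n$ to $D^*$ implies \eqref{eq:main}. So the convergence reduces to proving that $D\ge D^*$.

\begin{lemma}\label{lem:sphere}
Let $T$ have law $\mu_m$, with $m/n\to A>0$, and give it a uniform orientation $o$. Its contour and label functions, its flank lengths, and the distances in $\Lambda(T,o)$ converge jointly in law. The limit is the triple $(C,Z,D^*)$ of the Brownian sphere of area $A$, with marks at time $0$ and at an independent uniform time.
\end{lemma}

\begin{proof}
We obtain $T$ by marking two distinct uniform vertices of a uniform rooted tree and forgetting the root. A uniform time is almost surely alone in its $d_C$-class, so \ref{S1} gives the convergence of the coding. As above, any limit $D$ of the distances satisfies $D\le D^*$.

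By Corollary~\ref{cor:unif}, $\Lambda(T,o)$ is a uniform quadrangulation and its source is a uniform vertex. Replacing the source by $x(V)$ shows that $D(U,V)$ has the law of $Z(U)-\min Z$. By \ref{S2}, $D^*(U,V)$ has this law too. Thus $D(U,V)=D^*(U,V)$ almost surely, and $D=D^*$ by continuity.
\end{proof}

\subsection{Comparison with the sphere}
In each piece $T$, let $z$ be the first vertex of minimum label on the spine. With high probability it is not an end of the spine. Choose a corner of $z$ in each flank. These corners, together with the ends of the flanks, are the \emph{cut corners}. They divide the contour of $\uu_n$ into \emph{segments}, four per piece. Two segments \emph{face} each other if they run along the same part of a spine.

\begin{lemma}\label{lem:coupling}
For each segment $I$ of a piece $T$, one can construct an orientation $o_I$ of the plane tree $T$ that is uniform given $\uu_n$. It agrees with $o$ on all arcs contained in $I$, and on all arcs of level at least $\ell(z)$ contained in the facing segment.
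\end{lemma}

\begin{proof}
Say that $I$ runs from $a$ to $z$. The loops of level $i$ in $T$ correspond to the connected components $H$ of $\{\ell>i\}$: the loop goes once around $H$. We orient it as follows.
\begin{itemize}
\item If $H$ contains neither $a$ nor $b$, the loop is also a loop of $\uu_n$, and we keep its orientation.
\item If $a\in H$, one arc of the loop covers the beginning of $I$. So does one arc of level $i$ of $\uu_n$, and we copy its direction.
\item If $H$ contains $b$ but not $a$, we use a new fair coin.
\end{itemize}
The second rule is used at most once per level. The loops of $\uu_n$ that we have used are therefore distinct, and $o_I$ is uniform.

In both maps, directions propagate in the same way along consecutive common arcs. Suppose that $i\ge\ell(z)$. Then $z$ separates the components of $a$ and $b$. The latter has no arc in the two segments, and all arcs around the former, except the one through the cut corner at $a$, are common. Suppose now that $i<\ell(z)$. Then one component contains the whole spine. Its arcs that lie in the flank of $I$ are common, and they follow one another from the arc whose direction was copied. In both cases the two orientations agree where required.
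\end{proof}

Let $D^I_n$ be the rescaled distance in $\Lambda(T,o_I)$. By Lemmas~\ref{lem:scheme}(ii) and~\ref{lem:coupling}, on $G_n$ the law of $(T,o_I)$ is at most a constant times a mixture of the laws in Lemma~\ref{lem:sphere}. Such a domination passes to weak limits, and $\eps$ is arbitrary. It follows that $D_n^I$ is tight and that its only possible limit is $D_T^*$. It also follows that each limiting piece has the almost sure properties of a marked Brownian sphere. In particular:
\begin{itemize}
\item \ref{S3} and \ref{S4} hold for it;
\item its two marked times are alone in their $d_C$-classes, and are not one-sided local minima of $Z$;
\item the labels along its spine, which are Brownian, have a unique minimum.
\end{itemize}

Take a subsequence along which the codings, $D_n$ and all the $D_n^I$ converge jointly. By Skorokhod's theorem we may assume that they converge almost surely. The rest of the argument is deterministic, so we may extract further subsequences at will. In particular, the cut corners converge to \emph{cut times} $t_1,\dots,t_\kappa$.

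Let $B_j$ be the set of $s\in\TT$ such that $Z(s)$ is the minimum of $Z$ on an interval joining $s$ to $t_j$. It codes a geodesic from $t_j$ to the source. For $s,s'\in B_j$, the union of two such intervals joins $s$ to $s'$, so
\begin{equation}\label{eq:geo}
D^*(s,s')=|Z(s)-Z(s')|.
\end{equation}
Let $B=\bigcup_jB_j$. A time $s$ belongs to $B$ if and only if $Z(s)$ is the minimum of $Z$ between $s$ and an end of its segment. This description is the same in $\TT$ and in the circle of a piece.

\begin{lemma}\label{lem:local}
For $s$ in a piece $T$, we have $D^*(s,B)=D^*_T(s,B\cap T)$. The open balls of this radius around $s$ for $D^*$ and for $D_T^*$ coincide, and $D^*(s,\cdot)=D^*_T(s,\cdot)$ on them.
\end{lemma}

\begin{proof}
Consider a chain starting from $s$, in either circle. As long as it visits no cut time and its intervals contain none, it is also a chain in the other circle, of no larger cost. Suppose that a step from $s'$ uses an interval containing cut times. Let $r$ minimize $Z$ between $s'$ and the first of them. Then $r\in B$, and the step from $s'$ to $r$ lies in a segment and costs no more than the original one. So every chain from $s$ yields a chain in the other circle, of no larger cost, that ends either at the same point or in $B$.
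\end{proof}

\subsection{Proof of the convergence}
Give each vertex of $\qq_n$ a \emph{position} in $\TT$, namely the time of one of its corners in $\uu_n$. For the source, use a corner of minimum label. We make two observations about sequences of corners that converge in $\TT$.
\begin{enumerate}[label=(\alph*)]
\item\label{oa} Corners of the same vertex have $\sim$-equivalent limits, and the two ends of a chord have limits at $d_Z$-distance $0$. Hence the positions of adjacent vertices have limits at $D^*$-distance $0$.
\item\label{ob} Suppose that a corner has minimum label, or that its chord comes from an arc not contained in a segment. Then its label is minimal between itself and some cut corner, so its limit lies in $B$.
\end{enumerate}

\begin{lemma}\label{lem:short}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $P_n$ be paths in $\qq_n$ whose vertices all have positions at $D^*$-distance at least $\eps$ from $B$. If their ends converge to $s,t$ and their rescaled lengths converge to $r\le\delta$, then $D^*(s,t)\le r$.
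\end{lemma}

\begin{proof}
The minimum of $Z$ on a limiting spine is attained only at the class of a cut time. By compactness, we can choose $\delta<\eps$ so that every time of a spine at distance at least $\eps$ from $B$ has a label exceeding this minimum by more than $2\delta$.

Let $n$ be large. By \ref{oa} and \ref{ob}, $P_n$ avoids the source and the vertices carrying a cut corner, and each of its chords comes from an arc contained in a segment. It can thus change segment only at a vertex of a spine, and only to the facing segment. If it does so, the choice of $\delta$ shows that all its labels exceed $\ell(z)$.

In either case, Lemma~\ref{lem:coupling} shows that $P_n$ is also a path in $\Lambda(T,o_I)$ for some segment $I$, which we may assume fixed. Since $D_n^I\to D^*_T$, we get $D^*_T(s,t)\le r<\eps$. Lemma~\ref{lem:local} concludes.
\end{proof}

\begin{proof}[Proof of the convergence in Theorem~\ref{thm:closed}]
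Fix $s,t\in\TT$ and $\eps>0$. Take a geodesic of $\qq_n$ between corners that converge to $s$ and $t$. Let $N_j$ be the set of vertices whose position is at $D^*$-distance less than $\eps$ from $B_j$.

Follow the geodesic. On reaching some $N_j$, jump to the last vertex of the geodesic that lies in $N_j$, take one more step if possible, and continue. Each $j$ is used at most once. The geodesic is thus divided into at most $\kappa$ jumps, $\kappa$ single steps, and $\kappa+1$ stretches that avoid all the $N_j$. Divide the stretches into a bounded number of paths of rescaled length at most $\delta$. Extract a subsequence along which all division points and all lengths converge.

We now bound the $D^*$-distance between consecutive limit points. For a single step it is $0$, by \ref{oa}. For a short path it is at most the length, by Lemma~\ref{lem:short}. For a jump from $s'$ to $s''$ it is at most $|Z(s')-Z(s'')|+4\eps$, by \eqref{eq:geo}. Since labels change by $1$ along edges, this is at most the length of the skipped part plus $4\eps$. Summing,
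\[
D^*(s,t)\le D(s,t)+4\kappa\eps .
\]
With \eqref{eq:upper} this gives $D=D^*$. By Lemma~\ref{lem:scheme}(i), the law of $D^*$ does not depend on the subsequence, and \eqref{eq:main} follows.
\end{proof}

\subsection{Topology and dimension}\label{sec:topo}
By \ref{S3} and the properties of the marked times, a time whose $\sim$-class is not a singleton is not a one-sided local minimum of $Z$. So no time has a nontrivial class for both $\sim$ and $\{d_Z=0\}$. The union $\approx$ of these two relations is therefore a closed equivalence relation.

\begin{lemma}\label{lem:zero}
Almost surely, $D^*(s,t)=0$ if and only if $s\approx t$.
\end{lemma}

\begin{proof}
Suppose that $D^*(s,t)=0$. In a piece $T$, consider the times of $B$ with label $Z(s)$, together with $s$ if it lies in $T$. They meet finitely many classes of $\{D^*_T=0\}$: at most one for each cut time of $T$, and that of $s$. By \ref{S3}, each of these is a $d_C$-class or a $d_Z$-class of the circle of $T$. Its trace on a segment therefore meets at most two $\approx$-classes. So all these classes, for all pieces, are contained in a union $Y$ of finitely many $\approx$-classes, which are disjoint compact sets.

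Take chains from $s$ to $t$ with costs tending to $0$. Whenever the interval of a step contains cut times, insert the minimizers of $Z$ before the first and after the last of them. This does not increase the cost. Now every step either joins two points of $B$, or is a step of the circle of a piece. Each point of the chain is thus joined to $s$ or to a point of $B$ by a part of the chain that stays in one piece. All labels on the chain tend to $Z(s)$. By compactness, the points of the chain are uniformly close to $Y$.

Since $\approx$ is closed and $d_Z$ is continuous, consecutive points are eventually close to the same class in $Y$. Hence $t\approx s$. The converse is clear.
\end{proof}

We use a variant of \cite[\S2]{LGP}. Let $g$ be continuous on the boundary of a Euclidean disc. Then the convex hulls of the classes of $\{d_g=0\}$ partition the disc, and define a closed equivalence relation. Indeed, classes do not cross, and a limit of classes is contained in a class. To see that a point $x$ is covered, take the largest $r$ such that $x$ lies in the hull of a component $J$ of $\{g\ge r\}$. If $x$ were outside the hull of the class $J\cap\{g=r\}$, it would lie strictly beyond the chord of a component of $J\cap\{g>r\}$, and $r$ could be increased.

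\begin{proof}[End of the proof of Theorem~\ref{thm:closed}]
Draw the scheme on $\Sf$, with one edge per piece, and thicken each edge into a bigon. The boundary of this bigon is the circle of the piece, and the remaining face is a disc with boundary $\TT$. Partition each bigon by the hulls for its contour function, and the disc by the hulls for $Z$.

The hulls that are not points are pairwise disjoint and avoid the vertices of the bigons. We obtain a closed equivalence relation on $\Sf$ whose classes are points, arcs and closed discs. By Moore's theorem for surfaces \cite{RS}, \cite[\S25]{Dav}, the quotient of a closed surface by such a relation is homeomorphic to that surface. Each class meets $\TT$ in exactly one $\approx$-class, so this quotient is $\TT/{\approx}$. By Lemma~\ref{lem:zero}, the natural map $\TT/{\approx}\to\mathcal X_\Sf$ is a continuous bijection between compact spaces, hence a homeomorphism.

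The dimension is at most $4$, because $D^*\le d_Z$ and $Z$ is Hölder of every exponent below $\frac14$. In the Brownian sphere of a piece, the image of $B$ is a finite union of geodesics, which has volume $0$ by \ref{S4}. By Lemma~\ref{lem:local}, $\mathcal X_\Sf$ then contains an isometric copy of a ball of this sphere. Such a ball has positive volume, so it has dimension $4$ by \ref{S4} and the mass distribution principle.
\end{proof}

\section{Extension: surfaces with a boundary}\label{sec:holes}

We now allow $k\ge1$ numbered faces of arbitrary even degree, called \emph{holes}. Their contours need not be simple or disjoint.

\begin{theorem}\label{thm:boundary}
Fix $\Sf$ and integers $l_j=l_j(n)$ with $l_j/\sqrt{2n}\to L_j\in(0,\infty)$ for $1\le j\le k$. Let $\qq_n$ be uniform among rooted bipartite maps on $\Sf$ with $k$ holes of degrees $2l_1,\dots,2l_k$ and $n$ other faces, all of degree $4$. Then $(V(\qq_n),\gamma_n^{-1}d_{\qq_n})$, with the uniform measure, converges in law for the Gromov--Hausdorff--Prokhorov topology. The limit is almost surely homeomorphic to $\Sf$ with $k$ disjoint open discs removed, and has Hausdorff dimension $4$.
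\end{theorem}

The Brownian disc of area $A$ and perimeter $L$ is obtained by gluing a circle as follows \cite{BM1}. The function $C$ is a first-passage bridge from $L$ to $0$ of duration $A$, and $s\sim t$ if $C(s)=C(t)=\min_{[s,t]}C$. The function $Z$ is the sum of the head of the snake driven by $C-\underline C$ and of $\sqrt3\,\mathbf b(L-\underline C)$. Here $\underline C$ is the running minimum and $\mathbf b$ is an independent Brownian bridge of duration $L$.

Bettinelli \cite{Bet15} proved that a uniform labeled forest, planted along a uniform bridge, converges to $(C,Z)$, and that \ref{S3} and the Hölder bound hold for the disc. Property \ref{S2} holds as well. It follows, by re-pointing the discrete map, from the joint convergence of the distances to $D^*$ proved in \cite{BM1}. As the disc is known, we exclude the case $h=0$, $k=1$ from the theorem.

\subsection{The bijection with holes}
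Point the map and label it by distances. From a slope of label $i$ in a hole, follow the contour upwards until the next slope of label $i$, and declare these two slopes a \emph{pair}. Level loops and orientations are then defined as before. Peaks and selected slopes are called \emph{real} corners. A hole of degree $2l$ has $l$ of them, one for each descending step of its contour. For a coherent orientation, these are the corners marked in \cite{BDG}.

For each unselected slope of a hole, create inside the hole a leaf with the same label, attached to the lower neighbour of that slope. We call it a \emph{phantom}. Draw in the hole a red cycle through the real corners and the phantoms, in their cyclic order. In the quadrangles, draw red edges as before. Call $\uu$ the red map. Its \emph{holes} are the interiors of the red cycles.

The region between a red cycle and the original hole is divided into areas of the three usual kinds. There is a triangle at each valley, a digon at each selected slope, and a quadrilateral at each unselected slope. The vertices of this quadrilateral are the lower neighbour of the slope, its phantom, the next vertex of the red cycle upwards, and the slope itself. The labels along the red cycle are those of the original hole with the valleys deleted.

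\begin{proposition}\label{prop:holes}
This construction is a bijection that preserves level loops. Its image consists of the pairs $(\uu,o)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\uu$ is a labeled map on $\Sf$ with $k$ holes and one main face, and with $n$ edges that are not on a hole. Each edge of a hole has its other side in the main face.
\item No corner of a hole has two neighbours of larger label. Along hole $j$, the numbers of flat and of ascending edges add up to $l_j$.
\item Match each ascending edge of a hole with the next edge that descends back to the same label, and link their outer sides. Then $o$ orients the resulting level loops of the main face. Whenever the outer side of an edge of a hole is initial, the lower end of this edge has degree $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a real corner the red cycle plays the role of a red half-edge. Each phantom has one down-edge, and this edge only extends an existing fan or ends at the source. So, outside the red cycles, every sector has exactly one down-edge and every area has one red side. The proof in Section~\ref{sec:Phi} uses only this and the three kinds of areas. It shows that the outside of the red cycles is a single face, and that the black edges, phantom edges included, are the chords of an orientation $o$. Properties (i)--(iii) hold by construction.

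Conversely, given $(\uu,o)$, draw the chords in the main face. Call phantoms the vertices of degree $2$ required by (iii). Such a vertex is the initial corner of an arc, and by (ii) it is the end of no other arc. It thus receives no chord, and is a leaf of the black map. Erase the red edges and the phantoms. Along a hole, a flat edge borders a triangle, a terminal side a digon, and an initial side a quadrilateral. They become respectively a valley, a selected slope and an unselected slope, in the configurations described above. Elsewhere Section~\ref{sec:Lambda} applies, so the two constructions are inverse.
\end{proof}

Phantoms are leaves, so Lemma~\ref{lem:bound} remains valid.

\subsection{The law of the encoding}
Point $\qq_n$ uniformly, orient it uniformly, and root each hole uniformly. Then $(\uu,o)$ has probability proportional to $2^{-N}$. Let $\beta_j$ be the $\pm1$ bridge of labels around hole $j$ of $\qq_n$.

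Define the core of $\uu$ by deleting leaves, with no vertex $x_0$. A real corner is \emph{special} if its vertex is a node. If that node has degree more than $3$, detach the hole from it by inserting a branch of length $0$. The scheme then has $p$ special corners, each at its own node of degree $3$, together with $p$ \emph{hole edges} and $E$ other branches. There are finitely many schemes. Contracting each hole to a point gives a connected graph $\Gamma$ with $2h$ independent cycles.

Each real corner carries one tree. For a special corner, we take the tree in the next corner around its vertex. The other trees at the nodes go to the branches, as before. Hole $j$ thus carries a forest of $l_j$ trees. We regard these trees as attached to the peaks and pairs of $\beta_j$. The orientation then decides at which slope of a pair the tree is planted.

A level loop that enters a tree returns to the corner where it entered. So $\uu$ has three kinds of loops: those of the core, those inside a single tree, and one for each level $i$ with $\min_\uu\ell\le i<\min_{\rm core}\ell$. This list does not depend on the slopes at which the trees are planted.

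It follows that the bridges, special corners, branches and forests have joint probability proportional to $\pi$, where $\pi$ is the probability that a uniform orientation of the core selects all the special slopes. Given these data, $o$ is uniform conditioned on that event. We have $\pi=0$ or $2^{-p}\le\pi\le1$. If the special corners have distinct labels, $\pi$ is a product of one factor $\frac12$ per special slope. Choosing a special corner with this weight amounts to choosing the upper end of a step of $\beta_j$, with weight $\frac12$ per step.

There are $12^m2^lf_l(m)$ labeled forests with $l$ trees and $m$ edges, where $f_l(m)$ is the probability that a simple random walk first hits $-l$ at time $2m+l$. We have $f_{l_j}\le K/n$, and $nf_{l_j}$ converges locally uniformly to a positive continuous density.

\begin{lemma}\label{lem:schemeholes}
Lemma~\ref{lem:scheme} holds in this setting, the dominant schemes being those with the most edges and no branch of length $0$. The convergence in (i) is joint with that of the contour and label functions of the forests, and of the times of the special corners. Moreover, on $G_n$, the law of $\beta_j$ and its forest is at most $K/n$ times the sum, over $\eta n\le m\le n$, of the laws of a uniform bridge and an independent uniform forest with $m$ edges.
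\end{lemma}

\begin{proof}
Fix the bridges and the special corners. Each hole then acts as a vertex of $\Gamma$, with a free additive constant for its labels. Apply \eqref{eq:sums} along a spanning tree of $\Gamma$, and sum over sizes. A branch contributes $O(n^{1/2})$ if it is in the tree, $O(n^{1/4})$ otherwise, and at most $1$ if it has length $0$. The first forest, whose size is determined by the others, contributes $O(1/n)$, and the other forests at most $1$. Finally there are $O(n^{p/2})$ choices of special corners.

The total is $O(n^{(E+p-h)/2-1})$, uniformly in the bridges, and is of smaller order if a branch has length $0$. As in Lemma~\ref{lem:scheme}, parameters outside a large compact set contribute little, and on compact sets we have Riemann sums. In the limit, the special corners have distinct labels for almost all bridges, positions and additive constants, so $\pi$ has the product form above. Hence the bridges, the positions of the special corners and all the parameters converge jointly in law.

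Given the core and the real corners, the trees of hole $j$ in contour order form a uniform forest of given size. At any point of $\beta_j$, at most one pair per level straddles that point. The $y$-th real corner is therefore at position $2y+O(\max\beta_j-\min\beta_j)=2y+o(\sqrt n)$. The $O(\sqrt n)$ edges of the holes take negligible time. The coding functions thus converge as they do for the disc, and the special corners converge to first-passage times.

For the domination of a forest, fix $\beta_j$ and the forest, and let the size of one branch be determined by the others. On $G_n$ this gains a factor $K/n$, while the size of the forest has weight $f_{l_j}\le K/n$. Relative to the total, each size thus has probability at most $K/n$, as claimed. For a piece, fixing it to be $T$ replaces the contribution $n\cdot n^{-3/4}$ of its branch by at most $K12^{-m}n\cdot n^{-5/4}$, as before.
\end{proof}

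The circle $\TT$ is now the concatenation of the flanks of the pieces and of the portions of the forests between special corners. We define $Z$, $\sim$, $D^*$ and the limiting space as in Section~\ref{sec:scheme}. Section~\ref{sec:upper} applies unchanged, since there are only $O(\sqrt n)$ phantoms.

For $h=0$ and $k=1$, Proposition~\ref{prop:holes} says that a uniform bridge, a uniform forest and a uniform orientation encode a uniform pointed quadrangulation of the disc. The proof of Lemma~\ref{lem:sphere} then shows that its distances converge, jointly with its coding, to those of the Brownian disc.

\subsection{Comparison with the disc}
On each hole edge choose a vertex $z$ of minimum label. Add cut corners on both sides of the trees planted at $z$ and at the special corners. These finitely many trees have $o(n)$ edges in probability, because the forests are uniform given the core and the real corners. They therefore shrink to cut times. Each remaining \emph{hole segment} $I$ runs along a hole $j$, from a special vertex $a$ to a vertex $z$.

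\begin{lemma}\label{lem:couplingholes}
The disc formed by $\beta_j$ and its forest can be given an orientation for which $I$, with the directions of the arcs it contains, is the same as in $(\uu,o)$. Given the core and the trees, the law of this orientation is at most $2^p$ times the uniform law.
\end{lemma}

\begin{proof}
A loop inside a single tree, or through a pair with both slopes on $I$, is a loop both of the disc and of $\uu$. We keep its orientation. For each level $i<\ell(a)$, we orient the loop of the disc that runs along the first edge of $I$ like the loop of $\uu$ that does. We use new coins for the other loops. The loops of $\uu$ that we used are distinct, which gives the bound on the law.

Since $z$ has minimum label, the walk upwards from a slope of $I$ other than $z$ meets its partner before passing $z$, or else leaves $I$ through $a$. So every loop that has an arc in $I$, or a slope strictly between $a$ and $z$, is one of those we copied. The same trees are therefore planted at the same corners of $I$, and the arcs have the same directions.
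\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
Lemma~\ref{lem:coupling} holds for the pieces, with the same factor $2^p$. By Lemmas~\ref{lem:schemeholes} and~\ref{lem:couplingholes}, along a subsequence the disc attached to each hole segment $I$ converges, with its distances, to a glued circle. The law of this limit is absolutely continuous with respect to that of a Brownian disc of random area. Its circle shares with $\TT$ the interval $I$, with its labels and its relation $\sim$.

We let $I$ play the role of a piece, with this circle and its glued pseudo-metric in place of $D^*_T$. The proof of Lemma~\ref{lem:local} applies, since a chain can leave $I$ only through a cut time. In Lemma~\ref{lem:short}, a path that meets $I$ and avoids the vertices with cut corners stays in $I$, so it is also a path of the disc. The proofs of the convergence, of Lemma~\ref{lem:zero} and of the value of the dimension use nothing else, given \ref{S3} and the Hölder bound for the disc.

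It remains to find the topology. In a dominant scheme the holes are disjoint closed discs. Thicken each hole edge into a bigon as well, with one side on $\TT$ and the other on the hole. On the first side take the contour function of the forest. On the second, interpolate linearly between its two end values. Partition the bigon by the hulls of this function.

Each point of the second side lies in the same hull as a time where the contour is at its running minimum, and no hull contains two such points. These times are one-sided local minima of $C$, hence not of $Z$. So the nontrivial hulls are again disjoint. Leave the points inside the holes as singletons. By Moore's theorem the quotient of $\Sf$ is homeomorphic to $\Sf$, and the $k$ closed holes are embedded in it disjointly. The limiting space $\TT/{\approx}$ is the complement of their interiors. By the Schoenflies theorem, it is homeomorphic to $\Sf$ with $k$ disjoint open discs removed.
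\end{proof}

\end{document}
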